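\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\Int}{\mathcal{J}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\qedsymbol}{\textbf{q.e.d.}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Calibration}[Lemma]{Calibration inequality}
\numberwithin{equation}{section}

\begin{document}
\title{A proof of the two--lobe conjecture\\ in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
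\maketitle
\tableofcontents

\section{Introduction}
\subsection{The main result}

Let $F$ be a smooth immersion of a two--dimensional torus into the unit
sphere $S^n$, $n\geq3$, with mean curvature vector $H$. Its Willmore energy
$$\W(F)=\int(1+|H|^2)\,d\mathrm{vol}$$
is invariant under M\"obius transformations. It equals the integral of the
squared mean curvature of the stereographic image in $\R^n$. The Willmore
conjecture $\W\geq2\pi^2$ was proven for $n=3$ by F.\ C.\ Marques and
A.\ Neves \cite{MN}, and recently for all $n$ by R.\ Ni and P.\ Wang
\cite{NW}. We treat the finer problem of minimizing $\W$ within a conformal
class.

Every immersed torus is a conformal immersion of one of the flat tori
$$\T_{a,b}=\R^2\big/\big(\Z(2\pi,0)+\Z(2\pi a,2\pi b)\big),\qquad b>0.$$
The rectangular classes are represented by $a=0$ and $b\geq1$. Each of them
contains a distinguished embedded torus of revolution
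$F_b:\T_{0,b}\to S^3$ of constant mean curvature. For $b\leq\sqrt3$ it is
the \emph{homogeneous torus}, a product of two circles whose radii have ratio
$b$. For $b>\sqrt3$ it is the \emph{two--lobed Delaunay torus}
\cite{KSS,HP}. We construct these tori in Section~\ref{delaunay}. Their
energy is
\begin{equation}\label{w}
w(b)=2\pi\max_{0\leq t\leq1}\ \min_{0\leq h\leq1/2}G_b(t,h),
\end{equation}
where
\begin{equation}\label{G}
G_b(t,h)=2\pi b\,th^2+2\pi h\sqrt{1-t}+
4\!\!\int\limits_{z(1-z)\geq h^2}\!\!\sqrt{1-\frac{h^2}{z(1-z)}}\;
d\sqrt{z(1-t+tz)}.
\end{equation}
The function $w$ equals $\pi^2(b+1/b)$ on $[1,\sqrt3]$, is strictly
increasing on $[1,\infty)$, and tends to $8\pi$.

\begin{Theorem}\label{main}
Let $n\geq3$, $a\in\R$ and $b\geq1$. Every smooth conformal immersion
$F:\T_{a,b}\to S^n$ satisfies
$$\W(F)\geq w(b).$$
Equality holds if and only if $a\in\Z$ and $F$ coincides with $F_b$ up to a
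M\"obius transformation of $S^n$ and a translation of the torus.
\end{Theorem}

This determines the minimum and the unique minimizer in all rectangular
classes and all codimensions. For $n=3$ that is the \emph{two--lobe
conjecture} of \cite[Conjecture~1]{HP}, and the version for all $n$ is
conjectured in \cite{HHN}. Since $w(b)>2\pi^2$ for $b>1$, the theorem also
strengthens the inequality of \cite{NW}, which it implies
(Corollary~\ref{willmore}). For non--rectangular classes our inequality is
strict, and we do not determine the minimum.

\subsection{A transformation of the variational problem}

The problem has been approached from three sides.

M.\ U.\ Schmidt \cite{Sch} used the spectral curves of Dirac operators to
calculate a function of the conformal class. His preprint asserts that this
function bounds $\W$ from below for tori in $\R^3$, and that in the
rectangular classes the bound is attained by a unique surface. It conjectures
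that the same function is the minimum for tori in $\R^4$. For rectangular
classes with $b\leq\sqrt3$ its value is $\pi^2(b+1/b)$. The preprint has
remained unpublished, and the later literature treats the rectangular case as
open even in $\R^3$ \cite{HP,HHN}. We do not use its results.

Secondly, there is the direct method. Minimizers exist in every class whose
infimum is below $8\pi$ \cite{KS}. C.\ B.\ Ndiaye and R.\ Sch\"atzle
\cite{NS1,NS2} showed that $F_b$ is the minimizer when $b$ is sufficiently
close to $1$, in a neighbourhood depending on $n$. In $S^3$ the homogeneous
tori are stable for $b\leq\sqrt3$ \cite{KLo}. The two--lobed tori are stable
too, and they minimize among tori of revolution \cite{HHN}. Minimizers in
$S^3$ for some non--rectangular classes near the square class were found in
\cite{HN}.

Thirdly, P.\ Li and S.\ T.\ Yau \cite{LY} bounded $\W$ by the area of a
balanced M\"obius image, and this was refined in \cite{MR}. Ni and Wang
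\cite{NW} foliate the flat torus by closed geodesics. They estimate the curve
formed by the centres of mass of the images, again for one balanced M\"obius
image. Their work is the closest to ours. In particular, the centre curve and
the two elementary estimates in the proof of Proposition~\ref{moving} appear,
for a fixed M\"obius image, in \cite[Proposition~2.2]{NW}.

Our new ingredient is to let the M\"obius transformation vary from one closed
geodesic to the next. This leads to the following chain of problems.
\begin{description}
\item[1. Conformal immersions.] The M\"obius images of $F$, modulo
  isometries, are parameterized by the points of hyperbolic space $\Hyp$,
  which we call \emph{gauges}.
\item[2. Centre curves.] Every closed curve of gauges yields a closed centre
  curve $\gamma$ in $\Hyp$ and a first order lower bound for $\W$. For a torus
  of revolution $\gamma$ is the profile curve, familiar from \cite{LS}.
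\item[3. The reduced functional.] We use a family of curves of gauges
  depending on $O\in\Hyp$ and $t\in[0,1)$. For these the lower bound is an
  explicit functional of $\gamma$, invariant under rotations around $O$.
\item[4. Two multipliers.] Suppose that $\gamma$ surrounds $O$ and passes
  twice back and forth between its smallest and largest distance from $O$.
  Then the functional is bounded by a function of $t$ and of two Lagrange
  multipliers $E$ and $\ell$.
\end{description}

\subsection{The solution of the transformed problem}

Two facts solve the last problem.
\begin{description}
\item[Monotonicity.] For fixed $E$ and $\ell$ the bound is smallest at
  $t=E/(E+\ell^2)$. There it equals $G_b(t,\sqrt{E+\ell^2})$.
\item[Existence of a good gauge.] Brouwer's theorem provides $(O,t)$ such that
  $\gamma$ has the required shape and $E/(E+\ell^2)$ is the value of $t$ which
  realizes the maximum in \eqref{w}. The boundary case $t=0$ is treated
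  directly.
\end{description}
Some tools are classical. The convex potential of Section~\ref{cone} is that
of the conformal barycentre \cite{He,DE}. Our gauges are proximal points of
it in the sense of Moreau. The alternating extrema are modelled on Bonnesen's
minimal annulus \cite{Bo}, and the calibration is an instance of Jacobi's
principle of least action.

Section~\ref{centre} contains the reduction to curves, and
Section~\ref{reduced} the analysis of the reduced functional. In
Section~\ref{minimizers} we choose the gauge and prove Theorem~\ref{main}.

\section{The centre curves}\label{centre}

We fix $F:\T_{a,b}\to S^n$, use coordinates $(u,v)$ on $\R^2$, and put
$L=2\pi b$. For a function $\phi$ on the torus the average
$\av\phi=\frac1{2\pi}\int_0^{2\pi}\phi(u,v)\,du$ is an $L$--periodic function
of $v$, whatever the value of $a$.

\subsection{The light cone}\label{cone}

Let $\langle\cdot,\cdot\rangle$ be the Lorentz product of $\R^{n+1,1}$, and let
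$\Hyp=\{X\mid\langle X,X\rangle=-1,\ X_0>0\}$. On $T_X\Hyp=X^\perp$ we write
the product with a dot. The map $Y=(1,F)/|F_u|$ takes values in the light
cone, and $Y_u,Y_v$ are orthonormal. For $X\in\Hyp$ define
$$e^{-\lambda_X}=-\langle Y,X\rangle,\qquad f_X=e^{\lambda_X}Y-X.$$
Then $f_X$ is a conformal immersion into the unit sphere of $X^\perp$, with
conformal factor $e^{\lambda_X}$. For $o=(1,0)$ we have $f_o=F$, and every
$f_X$ is M\"obius congruent to $F$. Let $H_X$ and $K_X$ be its mean curvature
vector and Gau{\ss} curvature. The density
\begin{equation}\label{density}
(1+|H_X|^2-K_X)e^{2\lambda_X}=(1+|H_X|^2)e^{2\lambda_X}+\Delta\lambda_X
\end{equation}
is half the squared length of the trace--free second fundamental form times
the area element. It is therefore independent of $X$, and its integral is
$\W(F)$.

The derivative of $\lambda_X$ in the direction $T\in T_X\Hyp$ is $f_X\cdot T$.
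We put
$$\Phi_v(X)=-\av\lambda_X,\qquad m(v,X)=\av f_X=-\operatorname{grad}\Phi_v(X).$$
Since $f_X(\cdot,v)$ is not constant, $|m|<1$.

\begin{Lemma}\label{convex}
The Hessian of $\Phi_v$ is positive definite. There is a closed ball
$\ball\subset\Hyp$ around $o$ such that, on $\partial\ball$ and outside of
$\ball$, all $\Phi_v$ have positive radial derivative.
\end{Lemma}

\begin{proof}
Along a geodesic with unit tangent $T$ we have $X''=X$, so the second
derivative of $\Phi_v$ is $1-\av(f_X\cdot T)^2$. This is positive, because a
regular curve is not contained in $\{T,-T\}$.

For $X=(\cosh R,\sinh R\;\xi)$ with $\xi\in S^n$ we have
$-\langle Y,X\rangle\geq\cosh R\,|F-\xi|^2/(4|F_u|)$. The curves $F(\cdot,v)$
form a compact family of regular curves, so $\av\log|F-\xi|$ is bounded from
below uniformly in $v$ and $\xi$. Hence $\Phi_v(X)>\Phi_v(o)$ for all $v$ and
all large $R$. The claim follows from convexity.
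\end{proof}

\subsection{Moving gauges}

Let $X(v)$ be a smooth $L$--periodic curve in $\Hyp$, with velocity $T$ and
covariant derivative $D$. We write
\begin{gather*}
m=m(v,X(v)),\qquad \rho=\sqrt{1-|m|^2},\qquad
\gamma=\frac{X+m}{\rho},\qquad \sigma=|\gamma'|,\\
Q=Dm\cdot T+|T|^2-(m\cdot T)^2 .
\end{gather*}
The \emph{centre curve} $\gamma$ is a closed curve in $\Hyp$. The point
$\gamma(v)$ lies at distance $\artanh|m|$ from $X(v)$ in the direction of $m$.

\begin{Proposition}\label{moving}
We have
$$\W(F)\geq2\pi\int_0^L\big(\rho^2\max\{1,\sigma^2\}-Q\big)\,dv.$$
If equality holds and $\sigma\equiv1$, then
$Y(u,v)=\gamma(v)+e_1\cos u+e_2\sin u$ with constant orthonormal vectors
$e_1,e_2$ orthogonal to all $\gamma(v)$.
\end{Proposition}

\begin{proof}
Let $f$, $\lambda$ and $V$ denote $f_X$, $\lambda_X$ and $\partial_vf_X$,
where $X=X(v)$ is inserted after differentiating. Put $g=f-m$, so that
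$\av g=0$ and $\av|g|^2=\rho^2$. Put
$$e=\av e^{2\lambda}=\av|f_u|^2=\av|V|^2.$$

The periodic function $\av(\partial_v\lambda_X)|_{X=X(v)}$ has derivative
$\av(\partial_v^2\lambda_X|_{X=X(v)}+V\cdot T)$. Also
$\av\partial_u^2\lambda_X=0$. We evaluate \eqref{density} at $X=X(v)$, drop
the term $|H_X|^2$ and integrate. This gives
\begin{equation}\label{first}
\W(F)\geq2\pi\int_0^L\big(e-\av(V\cdot T)\big)\,dv.
\end{equation}
Differentiation of $X+f=e^\lambda Y$ yields $V=Df+T-(f\cdot T)f$. Since
$Df\perp f$, we obtain
\begin{align}
\av(V\cdot T)&=Q-\av(g\cdot T)^2,\label{VT}\\
e&=\av|Dg|^2+|Dm+T|^2-(m\cdot T)^2-\av(g\cdot T)^2.\notag
\end{align}
The derivative of $\rho\gamma=X+m$ is $T+Dm+(m\cdot T)X$. Comparing Lorentz
squares we find $\rho^2\sigma^2-\rho'^2=|Dm+T|^2-(m\cdot T)^2$. Therefore
\begin{equation}\label{second}
e+\av(g\cdot T)^2=\rho^2\sigma^2+\big(\av|Dg|^2-\rho'^2\big)\geq\rho^2\sigma^2,
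\end{equation}
where we applied the Cauchy--Schwarz inequality to $\rho\rho'=\av(g\cdot Dg)$.
On the other hand, Wirtinger's inequality gives $e=\av|g_u|^2\geq\rho^2$. So
$e+\av(g\cdot T)^2\geq\rho^2\max\{1,\sigma^2\}$, and the inequality follows
from \eqref{first} and \eqref{VT}.

Suppose equality holds and $\sigma\equiv1$. Then $g\cdot T=0$ and $e=\rho^2$,
and \eqref{second} gives $D(g/\rho)=0$. Hence the ordinary derivative of
$g/\rho$ with respect to $v$ vanishes. Equality in Wirtinger's inequality
means $g/\rho=e_1\cos u+e_2\sin u$. The Fourier coefficients of $|m+g|^2=1$
show that $e_1,e_2$ are orthonormal and orthogonal to $m$. They are orthogonal
to $X$ by construction. Finally $e^\lambda=|g_u|=\rho$, so
$Y=(X+m+g)/\rho=\gamma+g/\rho$.
\end{proof}

\subsection{A family of moving gauges}\label{family}

Let $O\in\ball$ and $t\in[0,1)$. Throughout we write $q=\sqrt{1-t}$. For $t=0$
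we put $X(v)=O$. For $t>0$ let $X(v)$ be the minimizer of
\begin{equation}\label{prox}
X\longmapsto\Phi_v(X)-\tfrac12\log\big(t-q^2\sinh^2s\big),\qquad s=\dist(O,X),
\end{equation}
on the open ball where the logarithm is defined. We describe the corresponding
centre curve in polar coordinates around $O$:
$$\gamma=\cosh r\;O+\sinh r\;\omega,\qquad \omega\in T_O\Hyp,\quad|\omega|=1.$$

\begin{Lemma}\label{gauges}
\begin{description}
\item[(i)] $X(v)$ is a smooth $L$--periodic curve in $\ball$. The point
  $\gamma(v)$ depends continuously on $(v,O,t)$, and $r$ is bounded by a
  constant independent of $(v,O,t)$.
\item[(ii)] $X(v)$ lies on the segment from $O$ to $\gamma(v)$, and
  $\tanh s=t\tanh r$.
\item[(iii)] If $O\in\partial\ball$, the outward normal component of
  $\sinh r\;\omega$ is not positive.
\end{description}
\end{Lemma}

\begin{proof}
Let $t>0$. The second summand of \eqref{prox} is smooth in $X$ and is an
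increasing convex function of $s$, so it is convex in $X$. It tends to
infinity at the boundary of its domain. By Lemma~\ref{convex} the minimizer
is unique and non--degenerate, hence smooth in $(v,O,t)$. The nearest point
projection onto $\ball$ does not increase $s$ and decreases $\Phi_v$ outside
of $\ball$, so $X(v)\in\ball$. Continuity at $t=0$ follows from
$\sinh^2s<t/q^2$. Since $|m(v,X)|$ is bounded away from $1$ for $X\in\ball$,
the distance $r$ is bounded.

At the minimizer $m$ points radially away from $O$, and
$$|m|=\frac{q^2\sinh s\cosh s}{t-q^2\sinh^2s}=\frac{q^2\tanh s}{t-\tanh^2s}.$$
Thus $r=s+\artanh|m|$, and the addition theorem gives $\tanh r=\tanh s/t$.
For $t=0$ statement (ii) is trivial. For $t>0$ statement (iii) follows from
(ii) and $X(v)\in\ball$. For $t=0$ it follows from Lemma~\ref{convex}, since
then $\omega$ is the direction of $-\operatorname{grad}\Phi_v(O)$.
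\end{proof}

By (ii), $|m|=\tanh(r-s)$ is a function $\mu$ of $r$ and $t$ alone. It is
convenient to use the increasing coordinate $z\in[0,1)$ in place of $r$:
$$z=\frac{q^2\sinh^2r}{1+q^2\sinh^2r},\qquad
\frac1{\sinh r}=q\sqrt{\frac{1-z}z},\qquad
\partial_rz=2z(1-z)\coth r.$$
Direct calculation gives
\begin{equation}\label{coefficients}
\begin{aligned}
\mu&=z\coth r=\sqrt{z(q^2+tz)},& 1-\mu^2&=(1-z)(1+tz),\\
A&:=\mu(\coth r-\mu)=(1-z)(q^2+tz),\qquad& B&:=\partial_r\mu-A=tz(1-z).
\end{aligned}
\end{equation}
The radial and angular speeds of $\gamma$ are $\alpha=r'$ and
$\beta=\sinh r\,|\omega'|$, so $\sigma^2=\alpha^2+\beta^2$. We define
\begin{equation}\label{lagrangian}
\Lag=(A+B)\alpha^2+A\beta^2+(1-\mu^2)(1-\sigma^2)_+ .
\end{equation}
For $t=0$ this equals $\sech^2r\,\max\{1,\sigma^2\}$, which also makes sense
at $r=0$.

\begin{Corollary}\label{reduction}
If $t=0$, or if $r$ is everywhere positive, then $\W(F)\geq2\pi\int_0^L\Lag\,dv$.
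\end{Corollary}

\begin{proof}
We show that $\Lag$ is the integrand of Proposition~\ref{moving}. For $t=0$
this is clear, since $Q=0$. Otherwise $T=s'\partial_s+\sinh s\;\omega'$ and
$Dm=\mu'\partial_s+\mu\cosh s\;\omega'$. With $\mu'=\rho^2(r'-s')$ we get
$$Q=\rho^2r's'+\sinh s\,(\mu\cosh s+\sinh s)|\omega'|^2.$$
From $\mu=\tanh(r-s)$ we have $\mu\cosh s+\sinh s=\rho\sinh r$ and
$\rho\sinh s=\sinh r-\mu\cosh r$, and also $\rho^2s'=(\rho^2-\partial_r\mu)r'$.
Hence $Q=(\rho^2-\partial_r\mu)\alpha^2+(1-\mu\coth r)\beta^2$. This gives
$\rho^2\sigma^2-Q=(A+B)\alpha^2+A\beta^2$.
\end{proof}

\section{The reduced functional}\label{reduced}

\subsection{Calibrations}

Let $t\in[0,1)$, $E\geq0$ and $\ell>0$. We consider the set
$$\Int=\Int(t,E,\ell)=\{r>0\mid A-E-\ell/\sinh r\geq0\}.$$
The function
\begin{equation}\label{concave}
\frac{A-E-\ell/\sinh r}{1-z}=q^2+tz-\frac E{1-z}-\frac{\ell q}{\sqrt{z(1-z)}}
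\end{equation}
is strictly concave in $z$ and tends to $-\infty$ at $0$ and $1$. So $\Int$ is
empty, or a single point at which \eqref{concave} has a double zero, or a
compact interval bounded by the only two zeroes of \eqref{concave}, which are
simple. At $z=1/2$ we have
\begin{equation}\label{middle}
A-E-\ell/\sinh r=\big(\tfrac14-E-\ell^2\big)+\big(\tfrac q2-\ell\big)^2.
\end{equation}

For $r\in\Int$ let $\beta_*$ be the positive solution of
\begin{equation}\label{betastar}
A-E-B(1-\beta_*^2)=\frac{\ell}{\beta_*\sinh r}.
\end{equation}
The left hand side is non--decreasing in $\beta_*$ and the right hand side is
strictly decreasing. So the solution is unique and smooth in all variables.
Moreover $\beta_*\leq1$, with equality exactly at the end points of $\Int$.
We put
$$\alpha_*=\sqrt{1-\beta_*^2},\qquad c=\frac{\ell}{2\beta_*\sinh r},\qquad
p=2(c+B)\alpha_*,\qquad I(t,E,\ell)=\int_\Int p\,dr.$$

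\begin{Calibration}\label{calibration}
For all $r\in\Int$, $\alpha\in\R$ and $\beta\geq0$,
$$\Lag\geq E+\frac{\ell\beta}{\sinh r}+p\,|\alpha|,$$
with equality if and only if $|\alpha|=\alpha_*$ and $\beta=\beta_*$.
\end{Calibration}

\begin{proof}
Let $k=A-c$. By \eqref{betastar}, $k=\frac12(A+E+B\alpha_*^2)>0$. By
\eqref{coefficients}, $k<A\leq1-\mu^2$. The difference of the two sides is
equal to
\[(c+B)(|\alpha|-\alpha_*)^2+c(\beta-\beta_*)^2+k(\sigma^2-1)_+
+(1-\mu^2-k)(1-\sigma^2)_+.\qedhere\]
\end{proof}

Suppose that $\Int$ has interior points. At these points the
Calibration inequality shows that
\begin{equation}\label{envelope}
p=\min_{0\leq\beta<1}\frac{\partial_r\mu\,(1-\beta^2)+A\beta^2-E-\ell\beta/\sinh r}
{\sqrt{1-\beta^2}},
\end{equation}
with minimum at $\beta_*$. The function $\alpha_*^2$ is smooth and has simple
zeroes at the ends of $\Int$. Hence $I$ is continuously differentiable and may
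be differentiated under the integral sign. By \eqref{envelope} we may keep
$\beta=\beta_*$ fixed when doing so. In particular
\begin{equation}\label{periods}
-\partial_EI=L_1:=\int_\Int\frac{dr}{\alpha_*},\qquad
-\partial_\ell I=\Theta_1:=\int_\Int\frac{\beta_*\,dr}{\alpha_*\sinh r}.
\end{equation}
These are the length and the polar angle of one passage through $\Int$ with
speeds $(\alpha_*,\beta_*)$.

\begin{Lemma}\label{monotonicity}
Let $E\geq0$ and $\ell>0$, and assume $h=\sqrt{E+\ell^2}<1/2$. Put
$t_0=E/h^2$. Then $\partial_tI(t,E,\ell)$ has the sign of $t-t_0$. For $t=t_0$
we have $\beta_*=h/\sqrt{z(1-z)}$ and
$$EL+2\pi\ell+4I(t_0,E,\ell)=G_b(t_0,h).$$
\end{Lemma}

\begin{proof}
By \eqref{middle} the interval $\Int$ has interior points for all $t\in[0,1)$.
Let $\dot\mu<0$ be the derivative of $\mu$ with respect to $t$ at fixed $r$.
Then $\partial_tA=\dot\mu(\coth r-2\mu)$. We use \eqref{envelope} and
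integrate by parts, noting that $\alpha_*$ vanishes at the ends of $\Int$:
$$\partial_tI=\int_\Int\Big(\alpha_*\partial_r\dot\mu
+\dot\mu(\coth r-2\mu)\frac{\beta_*^2}{\alpha_*}\Big)dr
=\int_\Int\frac{\dot\mu\beta_*}{\alpha_*}
\big(\partial_r\beta_*+(\coth r-2\mu)\beta_*\big)\,dr.$$
The logarithmic derivative of $\sqrt{z(1-z)}$ with respect to $r$ is
$\coth r-2\mu$. So the last bracket equals $\partial_ry/\sqrt{z(1-z)}$, where
$y=\beta_*\sqrt{z(1-z)}$. In terms of $y$ equation \eqref{betastar} reads
$$ty^2-E-q(1-z)\Big(\frac\ell y-q\Big)=0.$$
The left hand side is strictly increasing in $y$. At $y=\ell/q$ it has the
sign of $t-t_0$. Hence $\ell/y-q$ has the sign of $t-t_0$, and so has the
partial derivative of the left hand side with respect to $z$. Therefore
$\partial_ry$ has the sign of $t_0-t$. Since $\dot\mu<0$, the first claim
follows.

For $t=t_0$ we have $E=th^2$, $\ell=qh$ and $y\equiv h$. Then $\Int$ is the set
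$z(1-z)\geq h^2$. Moreover $c=q^2(1-z)/2$, so
$p=(A+B)\alpha_*=\alpha_*\partial_r\mu$. Thus $I=\int\alpha_*\,d\mu$ is the
integral in \eqref{G}.
\end{proof}

\subsection{The homogeneous tori and the Delaunay tori}\label{delaunay}

\begin{Lemma}\label{minimum}
For every $t\in[0,1]$ the function $G_b(t,\cdot)$ has a unique minimizer $h(t)$
in $[0,1/2]$. It is bounded from below by some $h_0>0$ independent of $t$.
We have $h(t)=1/2$ if and only if
\begin{equation}\label{criterion}
bt\leq\frac2{\sqrt{1+q^2}}-q.
\end{equation}
\end{Lemma}

\begin{proof}
Let $j(z)=(q^2+2tz)/\sqrt{q^2+tz}$. The integral in \eqref{G} equals
$$\int\frac{j(z)\sqrt{z(1-z)-h^2}}{2z\sqrt{1-z}}\,dz.$$
We substitute $z=\frac12+\delta\cos\phi$ with $\delta=\sqrt{1/4-h^2}$, and use
$\int_0^\pi d\phi/z=\pi/h$. For $0<h<1/2$ this gives
$$\partial_hG_b=2h\Big(tL-\int_0^\pi\psi\big(\tfrac12+\delta\cos\phi\big)\,d\phi\Big),
\qquad\psi(z)=\frac1z\Big(\frac{j(z)}{\sqrt{1-z}}-q\Big).$$
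We claim that $\psi$ is positive and strictly convex. For $t=1$ we have
$\psi=2/\sqrt{z(1-z)}$. For $t<1$ we write
$$\psi(z)=\frac1{\sqrt{1-z}}\int_0^1j'(\xi z)\,d\xi+q\,\frac{(1-z)^{-1/2}-1}z .$$
The function $j'=t(q^2+tz)^{-1/2}+\frac12tq^2(q^2+tz)^{-3/2}$ is zero or
log--convex. Since sums, integrals and products preserve log--convexity, the
first summand is convex. The second summand has positive Taylor coefficients.
This proves the claim.

Consequently the integral of $\psi$ is strictly increasing in $\delta$, that
is, strictly decreasing in $h$. For $z\geq1/2$ we have $j(z)\geq j(1/2)\geq1$
and so $\psi\geq(1-z)^{-1/2}-1$. Hence the integral tends to infinity as
$h\to0$, uniformly in $t$. At $h=1/2$ it equals
$\pi\psi(1/2)=2\pi(2/\sqrt{1+q^2}-q)$. All statements follow.
\end{proof}

\begin{Proposition}\label{saddle}
For each $b\geq1$ there is $t_b\in[0,1)$ which realizes the maximum in
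\eqref{w} and has the following properties, where $h_b=h(t_b)$.
\begin{description}
\item[(i)] If $b\leq\sqrt3$, then $t_b=1-b^{-2}$, $h_b=1/2$ and
  $w(b)=\pi^2(b+1/b)$.
\item[(ii)] If $b>\sqrt3$, then $t_b>0$ and $h_b<1/2$. For $t=t_b$,
  $E=t_bh_b^2$ and $\ell=h_b\sqrt{1-t_b}$ we have $4L_1=L$ and $4\Theta_1=2\pi$.
\end{description}
The function $w$ is strictly increasing and tends to $8\pi$.
\end{Proposition}

\begin{proof}
Let $M(t)=G_b(t,h(t))$. This function is continuous on $[0,1]$. Since the
minimizer is unique, $M$ is differentiable on $[0,1)$ with
$M'(t)=\partial_tG_b(t,h(t))$. The function $G_b(t,1/2)=tL/4+\pi q$ is strictly
concave and has its maximum $\frac\pi2(b+1/b)$ at $q=1/b$. For this value of
$q$ condition \eqref{criterion} is equivalent to $b\leq\sqrt3$. Since
$M\leq G_b(\cdot,1/2)$, this proves (i).

Let $b>\sqrt3$. Then $h(0)=1/2$ and $M'(0)=\frac\pi2(b-1)>0$. For $h\geq h_0$
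we have $G_b(t,h)=G_b(1,h)+2\pi qh+O(q^2)$ uniformly as $t\to1$. Hence
$M(t)>M(1)$ for $t$ near $1$. So $M$ has its maximum at some $t_b\in(0,1)$, and
$\partial_tG_b(t_b,h_b)=0$. If $h_b$ were $1/2$, this would force $q=1/b$, and
\eqref{criterion} would give $b\leq\sqrt3$. Therefore $h_b<1/2$, and
$(t_b,h_b)$ is a critical point of $G_b$. In the coordinates
$(E,\ell)=(th^2,qh)$, Lemma~\ref{monotonicity} and \eqref{periods} give
$$dG_b=(L-4L_1)\,dE+(2\pi-4\Theta_1)\,d\ell.$$
This proves (ii).

For $b'>b>1$ and $h>0$ we have $G_{b'}(t_b,h)>G_b(t_b,h)$. Together with (i)
this shows that $w$ is strictly increasing. Since $G_b(t,0)=4$, we have
$w\leq8\pi$. For fixed $t\in(0,1)$ the minimizer $h(t)$ tends to $0$ as
$b\to\infty$, and $M(t)$ tends to $4$.
\end{proof}

From now on we fix such a pair $(t_b,h_b)$. We define a closed curve of unit
speed and length $L$ in the hyperbolic plane, in polar coordinates
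$(r,\theta)$. In case (i) it is the circle $\sinh r=b$, on which $z=1/2$. In
case (ii) it consists of four consecutive passages through $\Int$, with
$r'=\pm\alpha_*$ and $\sinh r\;\theta'=\beta_*$. It is smooth, since $r$ solves
$r''=\frac12\partial_r(\alpha_*^2)$, and it closes by
Proposition~\ref{saddle}. In both cases $\beta=h_b/\sqrt{z(1-z)}$, and
$\theta$ increases strictly by $2\pi$. We put
$$F_b(u,v)=\big(\tanh r(v)\,e^{i\theta(v)},\ \sech r(v)\,e^{iu}\big)\in S^3.$$

\begin{Proposition}\label{model}
$F_b$ is a conformal embedding of $\T_{0,b}$ with constant mean curvature, and
$\W(F_b)=w(b)$.
\end{Proposition}

\begin{proof}
In the coordinates $(r,\theta,u)$ the metric of $S^3$ is
$\sech^2r\,(dr^2+\sinh^2r\,d\theta^2+du^2)$. So $F_b$ is a conformal embedding.
If $\kappa$ denotes the curvature of the curve, then
$\W(F_b)=\frac\pi2\int\kappa^2dv$ (compare with \cite{LS}), and the mean
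curvature is $\cosh r\,(\kappa/2-\beta\tanh r)$ up to sign.

Every curve of unit speed obeys $r''=\beta^2\coth r-\kappa\beta$. Our curve
obeys $r''=\beta^2(\coth r-2\mu)$, because $\beta\sqrt{z(1-z)}$ is constant.
Hence $\kappa=2\mu\beta$. By \eqref{coefficients} the mean curvature is the
constant $\pm t_bh_b/\sqrt{1-t_b}$. Integration by parts gives
$$\int_0^L\Lag\,dv=\int_0^L\big(-\mu r''+\mu(\coth r-\mu)\beta^2\big)\,dv
=\int_0^L\mu^2\beta^2dv=\frac14\int_0^L\kappa^2dv.$$
Along the curve the Calibration inequality~\ref{calibration} is an equality.
So the left hand side is $EL+2\pi\ell+4I=G_b(t_b,h_b)=w(b)/2\pi$.
\end{proof}

For $b>\sqrt3$ the function $r$ has minimal period $L/2$. Thus $F_b$ is an
embedded rotational torus of constant mean curvature with two lobes, that is,
the two--lobed Delaunay torus of this conformal class.

\subsection{Admissible multipliers}

We abbreviate
$$\vartheta=\frac{t_b}{1-t_b},\qquad S(t,E,\ell)=EL+2\pi\ell+4I(t,E,\ell).$$

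\begin{Corollary}\label{good}
If $\ell>0$ and $E=\vartheta\ell^2$, then $S(t,E,\ell)\geq w(b)/2\pi$ for all
$t\in[0,1)$. Equality implies $t=t_b$ and $E+\ell^2=h_b^2$.
\end{Corollary}

\begin{proof}
With $h=\sqrt{E+\ell^2}$ we have $E=t_bh^2$ and $\ell=h\sqrt{1-t_b}$. For
$h<1/2$, Lemma~\ref{monotonicity} and Lemma~\ref{minimum} give
$S(t,E,\ell)\geq G_b(t_b,h)\geq G_b(t_b,h_b)$, with equality only for $t=t_b$
and $h=h_b$. For $h\geq1/2$ we have
$S\geq EL+2\pi\ell\geq G_b(t_b,1/2)\geq G_b(t_b,h_b)$. Here equality forces
$h=h_b=1/2$ and $I=0$. Then \eqref{middle} must vanish, so $q=2\ell$ and
$t=t_b$.
\end{proof}

For $t=0$ we have $A=\sech^2r=1-z$, $B=0$ and
$p=\sqrt{(A-E)^2-\ell^2/\sinh^2r}$. For $E>0$ we extend $I$ and $S$
continuously to $\ell=0$ by $I(0,E,0)=\int_0^\infty(A-E)_+\,dr$. For
$0\leq E\leq1$ let
$$\ell_E=\max_{x\geq0}\Big(\frac x{1+x^2}-Ex\Big).$$
The maximum is attained at a single point $x_E\in[0,1]$, and $x_E<1$ for
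$E>0$. The set $\Int(0,E,\ell)$ has interior points for $0<\ell<\ell_E$, and
$I(0,E,\ell_E)=0$.

\begin{Lemma}\label{boundary}
If $\vartheta\ell^2<E\leq1$ and $0\leq\ell\leq\ell_E$, then
$S(0,E,\ell)>w(b)/2\pi$.
\end{Lemma}

\begin{proof}
First we show that $S(0,E,\cdot)$ is strictly decreasing on $[0,\ell_E]$. For
$0<\ell<\ell_E$ we use the coordinate $z=\tanh^2r$ in \eqref{periods}:
$$\Theta_1=\int_{z_0}^{z_1}\frac{\ell\,dz}{2z\sqrt{P(z)}},\qquad
P(z)=z(1-z-E)^2-\ell^2(1-z).$$
The monic cubic $P$ vanishes at the end points $z_0<z_1$ of $\Int$, and its
third zero is $z_2=\ell^2/(z_0z_1)$. So
$P=(z-z_0)(z_1-z)(z_2-z)<z_2(z-z_0)(z_1-z)$ on $(z_0,z_1)$. Hence
$$\Theta_1>\int_{z_0}^{z_1}\frac{\sqrt{z_0z_1}\,dz}{2z\sqrt{(z-z_0)(z_1-z)}}
=\frac\pi2,$$
and $\partial_\ell S=2\pi-4\Theta_1<0$.

If $\vartheta\ell_E^2\geq E$, we increase $\ell$ until $E=\vartheta\ell^2$, and
apply Corollary~\ref{good}. Otherwise we use
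$S(0,E,\ell)\geq S(0,E,\ell_E)=EL+2\pi\ell_E$. The right hand side is strictly
increasing in $E$, since its derivative is $L-2\pi x_E>0$ for $E>0$. By
continuity there is $E'\in[0,E)$ with $E'=\vartheta\ell_{E'}^2$, and
$\ell_{E'}>0$. Corollary~\ref{good} gives
$S(0,E,\ell)>S(0,E',\ell_{E'})\geq w(b)/2\pi$.
\end{proof}

\section{Absolute minimizers of the Willmore functional}\label{minimizers}

\subsection{The choice of the gauge}

We return to the centre curves of Section~\ref{family}. For given $(O,t)$ let
$r_0$ and $r_1$ be the minimum and the maximum of $r$, and put $x_i=\sinh r_i$.
As a function of $x=\sinh r$ the product $A\sinh r$ is
$$\varphi_t(x)=\frac{q^2x(1+x^2)}{(1+q^2x^2)^2}.$$
Let $x\mapsto Ex+\ell$ be the secant of $\varphi_t$ at $x_0$ and $x_1$, or the
tangent if $x_0=x_1$. The real numbers $E$ and $\ell$ depend continuously on
$(O,t)$.

\begin{Proposition}\label{choice}
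There exist $O\in\ball$ and $t\in[0,1)$ with the following properties.
\begin{description}
\item[Gauge (i)] If $r_0>0$, the curve $\omega$ is not contained in an open
  hemisphere.
\item[Gauge (ii)] If $r_0<r_1$, there are four points of $\R/L\Z$ in cyclic
  order at which $r$ takes the values $r_0,r_1,r_0,r_1$.
\item[Gauge (iii)] Either $E=\vartheta\ell|\ell|$, or $t=0$ and
  $E>\vartheta\ell|\ell|$.
\end{description}
\end{Proposition}

\begin{proof}
{\bf 1.} By Lemma~\ref{gauges} the numbers $x_i$ lie in a fixed compact
interval. On this interval $\varphi_t/q^2$ converges in $C^1$ to $x+x^3$ as
$t\to1$. Hence $E\geq q^2/2$ and $\ell=O(q^2)$, uniformly in $O$. We fix
$t_1\in(0,1)$ such that $E>\vartheta\ell|\ell|$ for $t=t_1$ and all $O\in\ball$.

\noindent{\bf 2.} We identify $\R/L\Z$ with the boundary of the closed unit
disc $\mathbb{D}$ by $v\mapsto e^{iv/b}$. For $\zeta\in\mathbb{D}$ let
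$\nu_\zeta$ be the harmonic measure on the boundary, which is the point
measure at $\zeta$ if $|\zeta|=1$. It depends weakly continuously on $\zeta$.
For $N\in\mathbb{N}$ we put
$$\xi_\pm=\frac{\int_0^Le^{iv/b}e^{\pm Nr(v)}dv}{\int_0^Le^{\pm Nr(v)}dv}
\in\mathbb{D}.$$
On $\ball\times\mathbb{D}\times[0,t_1]$ we consider the continuous vector field
with components
$$Z_1=\int\sinh r\;\omega\,d\nu_\zeta,\qquad
Z_2=\xi_+-(1-|\zeta|^N)\xi_--|\zeta|^N\zeta,\qquad
Z_3=\vartheta\ell|\ell|-E.$$
We apply Brouwer's theorem to the map which sends $(O,\zeta,t)$ to
$(\exp_OZ_1,\zeta+Z_2,t+Z_3)$ and then projects each component to the nearest
point of its factor. At a fixed point each $Z_i$ vanishes, or is an outward
normal at a boundary point of its factor. The second possibility is excluded
for $Z_1$ by Lemma~\ref{gauges}~(iii). It is excluded for $Z_2$, because
$Z_2=\xi_+-\zeta$ when $|\zeta|=1$. It is excluded for $Z_3$ at $t=t_1$ by the
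first step. So at the fixed point $Z_1=0$, $Z_2=0$, and
\emph{Gauge}~(iii) holds.

\noindent{\bf 3.} Let $N\to\infty$ along a subsequence for which the fixed
points, the points $\xi_\pm$ and the numbers $|\zeta|^N$ converge. We denote
the limits by $(O,\zeta,t)$, $\xi_\pm$ and $\chi$. The functions $r$ converge
uniformly. \emph{Gauge}~(iii) is a closed condition, and the equation $Z_1=0$
persists and implies \emph{Gauge}~(i).

Let $K_+$ and $K_-$ be the subsets of the unit circle on which the limit $r$ is
maximal and minimal. The weights $e^{\pm Nr}$ concentrate on $K_\pm$, so
$\xi_\pm$ lies in the convex hull of $K_\pm$. If $\chi>0$, then $|\zeta|=1$. In
this case $Z_1=0$ says that $r$ vanishes at $\zeta$, so $\zeta\in K_-$. The
equation $\xi_+=(1-\chi)\xi_-+\chi\zeta$ therefore shows in all cases that the
convex hulls of $K_+$ and $K_-$ intersect. If $r_0<r_1$ and \emph{Gauge}~(ii)
failed, then $K_+$ and $K_-$ would lie in two disjoint closed arcs. Such arcs
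have disjoint convex hulls.
\end{proof}

We shall use \emph{Gauge}~(i) through the lemma behind Fenchel's theorem. The
following proof is essentially that of \cite{Ho}.

\begin{Lemma}\label{fenchel}
A smooth closed curve in a unit sphere which is not contained in an open
hemisphere has length at least $2\pi$. If it is regular and has length $2\pi$,
it is a great circle traversed once.
\end{Lemma}

\begin{proof}
Let $P_1$ and $P_2$ divide the curve into two arcs of equal length. Some point
$P$ of the curve satisfies $P\cdot(P_1+P_2)\leq0$, which means
$\dist(P_1,P)+\dist(P,P_2)\geq\pi$. So the length is at least $2\pi$. In case
of equality the arc through $P$ consists of at most two geodesic segments. If
the curve is regular, this arc is half of a great circle. Then $P_2=-P_1$, so
the other arc is also half of a great circle, and by regularity both belong to
the same one.
\end{proof}

\subsection{The lower bound and the case of equality}

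\noindent{\it Proof of Theorem~\ref{main}.} We choose $(O,t)$ as in
Proposition~\ref{choice}.

\noindent{\bf 1. The signs of the multipliers.} Suppose
$E=\vartheta\ell|\ell|$ and $\ell\leq0$. Then $Ex+\ell\leq0$ for $x\geq0$.
Since $\varphi_t$ is positive on $(0,\infty)$, this forces $x_0=x_1=0$. But
then $E=\varphi_t'(0)>0$, a contradiction. So in the first alternative of
\emph{Gauge}~(iii) we have $\ell>0$ and $E=\vartheta\ell^2$. In the second
alternative $t=0$, and
$$E=\frac{1-x_0x_1}{(1+x_0^2)(1+x_1^2)},\qquad
\ell=\frac{x_0x_1(x_0+x_1)}{(1+x_0^2)(1+x_1^2)}=\varphi_0(x_0)-Ex_0.$$
Hence $\vartheta\ell^2<E\leq1$ and $0\leq\ell\leq\ell_E$.

\noindent{\bf 2. The inequality.} Suppose first that $\ell>0$. Then $r_0>0$,
because $\varphi_t(0)=0$. By the definition of $E$ and $\ell$ the function
\eqref{concave} vanishes at $r_0$ and $r_1$, and it has a double zero if they
coincide. So $\Int(t,E,\ell)=[r_0,r_1]$. Corollary~\ref{reduction} and the
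Calibration inequality~\ref{calibration} give
\begin{equation}\label{chain}
\frac{\W(F)}{2\pi}\geq\int_0^L\Lag\,dv\geq
EL+\ell\int_0^L|\omega'|\,dv+\int_0^Lp(r)|r'|\,dv\geq S(t,E,\ell).
\end{equation}
In the last step we used Lemma~\ref{fenchel} together with \emph{Gauge}~(i),
and the four passages through $\Int$ provided by \emph{Gauge}~(ii).

If $\ell=0$, then $t=0$, $r_0=0$ and $E=\sech^2r_1$. Along the curve $A\geq E$,
so $\Lag=A\max\{1,\sigma^2\}\geq E+(A-E)|r'|$ almost everywhere. With
\emph{Gauge}~(ii) we again obtain $\W(F)\geq2\pi S(0,E,0)$.

In the first alternative Corollary~\ref{good} now yields $\W(F)\geq w(b)$. In
the second alternative Lemma~\ref{boundary} yields $\W(F)>w(b)$.

\noindent{\bf 3. The case of equality.} By Proposition~\ref{model} equality
holds for $F_b$. Conversely, let $\W(F)=w(b)$. Then the first alternative
holds. By Corollary~\ref{good} we have $t=t_b$ and $E+\ell^2=h_b^2$, and all
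inequalities in \eqref{chain} are equalities. Thus $|r'|=\alpha_*$ and
$\beta=\beta_*>0$ everywhere, so $\sigma\equiv1$. The curve $\omega$ is regular
and has length $2\pi$. By Lemma~\ref{fenchel} it is a great circle, and
$\gamma$ lies in a hyperbolic plane through $O$.

If $b\leq\sqrt3$, then $\Int$ is the single point $\sinh r=b$. If $b>\sqrt3$,
each of the four passages takes at least the time $L_1=L/4$. So they are
monotone and fill the whole period. In both cases $\gamma$ is congruent to the
curve of Section~\ref{delaunay}, after a translation of $v$.

Proposition~\ref{moving} gives $Y=\gamma(v)+e_1\cos u+e_2\sin u$, where $e_1$
and $e_2$ are orthogonal to the three--dimensional span of $\gamma$. Since $Y$
and $\gamma$ are invariant under $(u,v)\mapsto(u+2\pi a,v+L)$, the number $a$
is an integer. A Lorentz transformation carries $Y$ to
$(\cosh r,\sinh r\,e^{i\theta},e^{iu},0,\dots,0)$, which is the lift of $F_b$.
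\hfill{\bf q.e.d.}

\subsection{Consequences}

Every conformal class has a reduced representative $\T_{a,b}$ with
$|a|\leq1/2$ and $a^2+b^2\geq1$. The product of the area and the first
eigenvalue of the flat Laplacian is then $4\pi^2/b$. Li and Yau \cite{LY}
proved that this product is at most $2\W(F)$ for every conformal immersion $F$
into a sphere. Together with Theorem~\ref{main} we obtain

\begin{Corollary}\label{willmore}
Let $F$ be an immersed torus in $S^n$ with reduced representative $\T_{a,b}$.
Then $\W(F)\geq2\pi^2/b$ for $b\leq1$, and $\W(F)\geq w(b)$ for $b\geq1$. In
particular $\W(F)\geq2\pi^2$, with equality only for the M\"obius images of the
Clifford torus $F_1$.\qed
\end{Corollary}

The last sentence is the theorem of Ni and Wang. Finally, it is known that the
conformal classes of tori with energy at most $8\pi-\varepsilon$ stay in a
compact set \cite{KLi,Ri}. Since $w$ is an increasing bijection from
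$[1,\infty)$ onto $[2\pi^2,8\pi)$, we get the optimal bound for $b$.

\begin{Corollary}
If $\W(F)<8\pi$, then $b\leq w^{-1}(\W(F))$, with equality exactly for the
M\"obius images of the tori $F_b$. For $\W(F)\leq4\pi^2/\sqrt3$ this reads
$$b\leq\frac{\W(F)+\sqrt{\W(F)^2-4\pi^4}}{2\pi^2}.$$
\qed
\end{Corollary}

\end{document}
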